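\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\E}{\mathbb{E}}

\title{Fully Dynamic $(1+\eps)$-Approximate Flows in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic algorithm for $(1+\eps)$-approximate all-pairs max flow in capacitated $n$-vertex graphs that exclude a fixed minor. For all constants $\eps,\delta>0$, it has $O(n^{\delta})$ expected amortized update and query time against an oblivious adversary. Comparable bounds were known only for planar graphs, where they rest on planar duality. For minor-free graphs, the known algorithms lose either a constant factor with about $n^{6/7}$ time per operation, or a polylogarithmic factor with $n^{\delta}$ time. Our algorithm also answers maximum concurrent multicommodity flow queries within a factor $1+\eps$, which to the best of our knowledge is new even for planar graphs.

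Both results come from a dynamic vertex sparsifier that is a minor of the current graph and has size linear in the number of terminals. The main tool is a new separator theorem. After a random contraction that increases each flow value by a factor $1+\tilde O(1/\sqrt N)$ in expectation, any set of at most $N$ terminals in a minor-free graph has a balanced separator of size $\tilde O(\sqrt N)$. These bounds depend neither on the size of the graph nor on its capacities.
\end{abstract}

\section{Introduction}
A \emph{fully dynamic} graph algorithm answers queries about a graph while edges are inserted and deleted. In the \emph{all-pairs max flow} problem the edges have capacities, and a query asks for the value of a maximum flow between two given vertices. A general approach to such problems is \emph{vertex sparsification}. One replaces the graph by a much smaller graph that behaves almost identically on a set of \emph{terminals}, and answers queries on the small graph.

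Goranci, Henzinger and Peng~\cite{GHP17} proposed this approach as a way to carry dynamic algorithms from planar graphs to \emph{minor-free} graphs, that is, graphs with no $K_h$-minor for a fixed $h$. For max flow they obtained an $O(1)$-approximation with $\tilde O(n^{6/7})$ time per operation, and an $O(\log^4 n)$-approximation with about $n^{2/3}$ time. Since then, a polylogarithmic approximation with $O(n^\delta)$ time has been found for general graphs~\cite{GHKMZ26}. For planar graphs with a fixed embedding, Filtser, Goranci, Momeni, Patel and Probst Gutenberg~\cite{FGMPP26} recently achieved a $(1+\eps)$-approximation with $n^{o(1)}$ time. Their algorithm turns cuts into shortest paths in the dual graph, and this step is unavailable as soon as one apex vertex is added to a planar graph.

In this paper we obtain a $(1+\eps)$-approximation with $O(n^\delta)$ time for all minor-free graphs. Since we never pass through cuts, the result also holds for multicommodity flows.

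\subsection{Our Results}
Throughout, graphs are undirected, capacities lie between $1$ and $n^{O(1)}$, and the graph starts with no edges. Updates must keep the graph $K_h$-minor-free, but need not respect any embedding or decomposition. The sequence of operations is \emph{oblivious}, i.e., it does not depend on the random choices of the algorithm.

\subsubsection{Max Flow and Multicommodity Flow}
We support the following operations:
\begin{itemize}
\itemsep0.1em
\item \textsc{Insert}$(u,v,c)$ and \textsc{Delete}$(u,v)$: add the edge $uv$ with capacity $c$, or remove it.
\item \textsc{MaxFlow}$(s,t)$: return the value of a maximum $s$--$t$ flow.
\item \textsc{ConcurrentFlow}$(D)$: given demands $D$ on $k$ pairs of vertices, return the largest $\lambda$ such that $\lambda D$ can be routed within the capacities.
\end{itemize}

\begin{theorem}\label{thm:flow}
Fix $h$ and $\eps,\delta\in(0,1)$. For $n$-vertex $K_h$-minor-free graphs there is a data structure that supports \textsc{Insert}, \textsc{Delete} and \textsc{MaxFlow} in $O(n^\delta)$ expected amortized time, and \textsc{ConcurrentFlow} in $O(kn^\delta)+(k\log n)^{O(1)}$ expected amortized time. Each answer is at least the true value, and with high probability at most $1+\eps$ times the true value.
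\end{theorem}

\subsubsection{Vertex Sparsifiers and Separators}
Informally, a random graph $H$ is a \emph{$q$-sparsifier} of $(G,K)$ if flow values among the terminals $K$ are never smaller in $H$ than in $G$, and each of them is at most $q$ times larger in expectation (see Definition~\ref{def:spars}). Theorem~\ref{thm:flow} follows from the next result.

\begin{theorem}\label{thm:spars}
Fix $h$ and $\eps,\delta\in(0,1)$. Let $G$ be an $n$-vertex $K_h$-minor-free graph with terminal set $K$, subject to insertions and deletions of edges and of terminals. In $O(n^\delta)$ expected amortized time per operation, one can maintain a reweighted minor of $G$ with $O(|K|+1)$ edges that is, at every time, a $(1+\eps)$-sparsifier of $(G,K)$.
\end{theorem}

The proof is built on the following static theorem. Its logarithms are in $N$, not in $n$, and this is essential for our application.

\begin{theorem}\label{thm:sep}
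Fix $h$. Let $G$ be a capacitated $K_h$-minor-free graph with terminal set $K$, and let $N\ge\max\{2,|K|\}$. In expected polynomial time one can contract a random set of edges, without identifying two terminals, such that the resulting graph $H$ has the following properties.
\begin{enumerate}
\itemsep0.1em
\item Deleting some $O(\sqrt N\log^2N)$ vertices of $H$ leaves at most $|K|/2$ terminals in each component.
\item $H$ is a $\bigl(1+O(\log^2N/\sqrt N)\bigr)$-sparsifier of $(G,K)$.
\end{enumerate}
\end{theorem}

\paragraph{Remark.} The constants in Theorems~\ref{thm:flow} and~\ref{thm:spars} depend on $h,\eps,\delta$ through a compactness argument, and we have no explicit bound on them. The algorithm itself is uniform and does not need such a bound. For single-commodity flow in a fixed planar embedding, \cite{FGMPP26} remains stronger, as it is deterministic and allows $\eps=1/\mathrm{polylog}\,n$. Our time bounds are amortized, whereas those of~\cite{GHP17} hold in the worst case.

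\subsection{Our Techniques}
As in~\cite{GHP17}, we divide the graph into regions and replace each region by a sparsifier on its boundary. To reach time $n^\delta$, this step must be applied repeatedly to its own output, as in~\cite{CGHPS20,FGPP24}. We therefore need a sparsifier that has almost linear size, keeps the graph minor-free, and changes little when a terminal is added.

\paragraph{Separators by contraction.} Chang, Krauthgamer and Tan~\cite{CKT22} sparsify planar distances by splitting an instance in two, at the price of a few new terminals and a small error. Theorem~\ref{thm:sep} is such a splitting step for flows. By R\"acke's exchange of capacities and lengths~\cite{Rac08}, it suffices to prove it against one length function. We pick $\tilde O(N)$ centers such that every ball without a center has volume below $1/N$. We then look for a separator, possibly with very many vertices, that can be contracted onto few centers inside a zone of small volume. If no such separator existed, an auxiliary graph would carry a large uniform flow, and random paths of this flow would form a $K_h$-minor. This use of flows and crossings follows~\cite{BLR10,Mat14,KL24}. The new ingredient is the auxiliary graph, together with the bound on crossings in terms of center-free balls.

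\paragraph{Few terminals.} The errors of the recursive splits form a convergent series, so we can continue until each part has a constant number of terminals. We replace such a part by a reweighted minor of constant size. Its existence follows from the Graph Minor Theorem and compactness, once the different scales of capacity have been decoupled. This step is an approximate analogue of protrusion replacement~\cite{BFLPST16}.

\paragraph{Updates.} A new terminal may already have been contracted, and then we must redo a split and everything below it. For a part with $k$ terminals this changes $O(k)$ edges. We choose $N$ slightly below $k^2$. The separator still has sublinear size, and we ensure that any fixed vertex is contracted with probability only slightly above $1/k$. The expected number of changes is then an arbitrarily small power of $k$.

\subsection{Related Work}
Exact max flow in plane graphs can be maintained in $\tilde O(n^{2/3})$ time per operation~\cite{INSW11}. In general graphs, fast fully dynamic algorithms for max flow and multicommodity flow lose polylogarithmic or $n^{o(1)}$ factors~\cite{CGHPS20,GRST21,GHKMZ26}. A $(1+\eps)$-approximation for all-pairs max flow is known in the partially dynamic setting, with $\tilde O(n^2)$ total time~\cite{GKPZZ26}.

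Englert et al.~\cite{EGKRTT14} constructed random minors on the terminals that preserve flows in minor-free graphs up to a constant factor. Chen and Tan~\cite{CT25} gave $(1+\eps)$ cut sparsifiers of near-linear size for planar graphs. The study of $(1+\eps)$ flow sparsifiers was begun by Andoni, Gupta and Krauthgamer~\cite{AGK14}. Already for six terminals, bounded size is impossible for exact flow sparsifiers~\cite{KM23}, and also for $(1+\eps)$ flow sparsifiers obtained only by identifying vertices~\cite{CT24}. This is why our base case also deletes and reweights edges. Flow arguments have recently been used to find separators that are covered by few balls in graphs excluding a fat minor~\cite{BLPP26}.

\section{Preliminaries}\label{sec:prelim}
We assume $h\ge5$ and that $\eps$ is rational. Constants in $O(\cdot)$ may depend on all fixed parameters. The exponent of a ``polynomial'' running time depends at most on $h$. In running times, $\tilde O(\cdot)$ hides a factor $\log^{O(1)}n$ whose exponent may depend on all fixed parameters.

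\paragraph{Basic Definitions.} A \emph{network} $G=(V,E,c)$ is a multigraph with positive capacities. Let $K\subseteq V$, and let $\sigma\ge0$ assign a profit to each pair of distinct terminals. We write $\val_G(\sigma)$ for the maximum profit of a feasible multicommodity flow, where each unit sent between $a$ and $b$ earns $\sigma(a,b)$. By linear programming duality,
\begin{equation}\label{eq:dual}
\val_G(\sigma)=\min\Bigl\{\sum_{e}c(e)\ell(e)\ :\ \ell\ge0,\ \dist_\ell(a,b)\ge\sigma(a,b)\text{ for all pairs }a,b\Bigr\}.
\end{equation}
We call $\sum_ec(e)\ell(e)$ the \emph{volume} of $\ell$. Equivalently, $\val_G(\sigma)$ is the minimum of $\sum_{uv\in E}c(uv)d(u,v)$ over pseudometrics $d$ on $V$ with $d\ge\sigma$ on $K$. The function $\val_G$ is monotone, subadditive and homogeneous. It is the support function of the down-closed polytope $\mathcal D(G)$ of routable demands. Hence the maximum concurrent flow value for a demand $D\neq0$ is
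\begin{equation}\label{eq:conc}
\lambda_G(D)=\min\bigl\{\val_G(\sigma)/\langle D,\sigma\rangle\ :\ \sigma\ge0,\ \langle D,\sigma\rangle>0\bigr\}.
\end{equation}

A \emph{$K$-minor} of $G$ is obtained by deleting edges, deleting non-terminals, and contracting edges without identifying two terminals. Its edges may be given arbitrary positive capacities.

\paragraph{Vertex Sparsification.} We use the following notion.
\begin{definition}\label{def:spars}
A random network $H$ with $K\subseteq V(H)$ is a \emph{$q$-sparsifier} of $(G,K)$ if for every $\sigma$ we have $\val_H(\sigma)\ge\val_G(\sigma)$ always, and $\E[\val_H(\sigma)]\le q\cdot\val_G(\sigma)$.
\end{definition}
If $H$ is a $q$-sparsifier of $(G,K)$ and, conditioned on $H$, the network $H'$ is a $q'$-sparsifier of $(H,K)$, then $H'$ is a $qq'$-sparsifier of $(G,K)$.

\begin{lemma}[Decomposability]\label{lem:glue}
Let $G$ be the union of edge-disjoint networks $G_i$. Let $K_i\subseteq V(G_i)$ contain every vertex of $G_i$ that lies in $K$ or in another $G_j$. Let $H_i$ be a $K_i$-minor and a $q$-sparsifier of $(G_i,K_i)$, whose vertices outside $K_i$ are private to it. Then $H=K\cup\bigcup_iH_i$ is a $K$-minor and a $q$-sparsifier of $(G,K)$.
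\end{lemma}
\begin{proof}
The minor operations in different parts do not interfere, so $H$ is a $K$-minor. Let $K'=K\cup\bigcup_iK_i$. We claim that
\[
\val_G(\sigma)=\min_d\sum_i\val_{G_i}(d|_{K_i}),
\]
where $d$ ranges over pseudometrics on $K'$ with $d\ge\sigma$ on $K$. For ``$\ge$'', restrict an optimal pseudometric on $V$. For ``$\le$'', give each $G_i$ optimal lengths for $d|_{K_i}$. A path between terminals breaks at the vertices of $K'$ into subpaths, each within one $G_i$. Each subpath is at least as long as the $d$-distance of its ends, so the lengths are feasible by the triangle inequality. The same formula holds for $H$. This gives $\val_H\ge\val_G$, and inserting the optimal $d$ for $G$ bounds the expectation.
\end{proof}

\paragraph{Graph $r$-Divisions.} Reed and Wood~\cite{RW09} find a balanced separator of size $O(n^{2/3})$ in a $K_h$-minor-free graph in linear time. The standard recursion~\cite{Fre87} gives the following. A \emph{boundary} vertex is one that belongs to more than one region.
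\begin{fact}\label{fact:div}
Let $r$ exceed a suitable constant. The $m$ edges of a simple $K_h$-minor-free graph can be partitioned in $O(m\log m)$ time into regions with $O(r)$ edges each, such that the numbers of boundary vertices of the regions sum to $O(m/r^{1/3})$.
\end{fact}

\paragraph{Tools for Minor-Free Graphs.} The balls of a $K_h$-minor-free graph have VC-dimension at most $h-1$~\cite{CEV07,BT15}. This extends to positive rational edge lengths by subdividing edges. The net theorem of Haussler and Welzl~\cite{HW87} then gives the first of the following facts.

\begin{fact}\label{fact:net}
Given a $K_h$-minor-free graph with positive edge lengths, vertex masses $\mu$ with $\mu(V)\le2$, and $N\ge2$, one can find in expected polynomial time a set of $O(N\log N)$ vertices that meets every ball of mass at least $1/N$.
\end{fact}

\begin{fact}[Connected $0$-extension~\cite{EGKRTT14}]\label{fact:zero}
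There is a constant $\alpha=\alpha(h)$ with the following property. Given a connected $K_h$-minor-free graph with edge lengths and a nonempty set $C\subseteq V$, one can sample in polynomial time a map $\varphi:V\to C$ that fixes $C$ pointwise, has connected fibres, and satisfies $\E[\dist(\varphi(u),\varphi(v))]\le\alpha\cdot\dist(u,v)$ for all $u,v\in V$.
\end{fact}

\begin{fact}[Robertson and Seymour~\cite{RS95,RS04,RS10}]\label{fact:rs}
Every infinite sequence of finite graphs that contain the same finite terminal set $K$ has an infinite subsequence in which each graph is a $K$-minor of all later ones. Whether a fixed graph is a $K$-minor of a given graph can be decided in cubic time.
\end{fact}

\section{Separators by Contraction in Minor-Free Graphs}\label{sec:sep}
We prove Theorem~\ref{thm:sep} in a stronger form that survives later updates.

\subsection{Retractions as Vertex Sparsifiers}
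A \emph{retraction} of $(G,K)$ is a map $\varphi:V\to V$ with $\varphi\circ\varphi=\varphi$ that has connected fibres and fixes every terminal. A vertex $v$ is \emph{moved} if $\varphi(v)\ne v$. The network $G_\varphi$ on $\varphi(V)$ has an edge $\varphi(u)\varphi(v)$ of capacity $c(uv)$ for each edge $uv$ of $G$, with loops discarded.

Each of our retractions comes with a \emph{detour} $Q(uv)\subseteq E$ for every edge $uv$. We require that every edge of $Q(uv)$ has a moved endpoint, and that $Q(uv)\cup\{uv\}$ contains a path from $\varphi(u)$ to $\varphi(v)$. We define
\[
\load(e)=\sum_{uv\,:\,e\in Q(uv)}c(uv).
\]

\begin{lemma}\label{lem:load}
Let $K'\supseteq K$ contain no moved vertex, and let $G'$ arise from $G$ by deleting some edges with both ends in $K'$. Then $G'_\varphi$ is a $K'$-minor of $G'$. If $\sigma$ is a profit vector on $K'$ and $d$ is an optimal pseudometric for $\val_{G'}(\sigma)$, then
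\[
\val_{G'}(\sigma)\le\val_{G'_\varphi}(\sigma)\le\val_{G'}(\sigma)+\sum_{xy\in E(G')}\load(xy)\,d(x,y).
\]
\end{lemma}
\begin{proof}
Edges inside a fibre or on a detour have a moved endpoint, so they are still present in $G'$. Hence $G'_\varphi$ is a contraction of $G'$, and it routes every flow that $G'$ routes. For the upper bound, restrict $d$ to $\varphi(V)$ and use $d(\varphi(u),\varphi(v))\le d(u,v)+\sum_{xy\in Q(uv)}d(x,y)$.
\end{proof}

A set $C\subseteq\varphi(V)$ is \emph{balanced} if each component of $G_\varphi-C$ contains at most $|K|/2$ terminals. By Lemma~\ref{lem:load}, the next lemma implies Theorem~\ref{thm:sep}.

\begin{lemma}\label{lem:sep}
Let $G$ be $K_h$-minor-free and $N\ge\max\{2,|K|\}$. In expected polynomial time one can sample a retraction and a balanced set of size $O(\sqrt N\log^2N)$ such that, for some $\eta=O(\log^2N/\sqrt N)$,
\[
\E[\load(e)]\le\eta\,c(e)\ \text{ for every edge }e,\qquad \Pr[v\text{ is moved}]\le\eta\ \text{ for every vertex }v.
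\]
\end{lemma}

We derive it from a weighted version.

\begin{lemma}\label{lem:weighted}
In the setting of Lemma~\ref{lem:sep}, let positive edge lengths $\ell$ and positive vertex weights $p$ satisfy $\sum_ec(e)\ell(e)+\sum_vp(v)\le1$. In expected polynomial time one can find a retraction and a balanced set of size $O(\sqrt N\log^2N)$ such that
\[
\sum_e\load(e)\ell(e)+\sum_{v\text{ moved}}p(v)\le\eta_0,\qquad\text{where }\eta_0=O(\log^2N/\sqrt N).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
We use multiplicative weights. Let $M=|E|+|V|$; we may assume $M\ge2$. Associate with a retraction the vector $a$ with $a_e=\load(e)/c(e)$ for edges, $a_v=1$ for moved vertices, and $a_v=0$ for other vertices. Given a positive probability vector $y$ on $E\cup V$, Lemma~\ref{lem:weighted} with $\ell(e)=y_e/c(e)$ and $p(v)=y_v$ yields a retraction with $\langle y,a\rangle\le\eta_0$.

Start with weights $\omega_j=1$ for $j\in E\cup V$, and run $T=\lceil M\log_2M\rceil$ rounds. In each round, let $y$ be the average of $\omega/\|\omega\|_1$ and the uniform vector. The retraction obtained satisfies $a_j\le2\eta_0M$ for all $j$, and $\langle\omega,a\rangle\le2\eta_0\|\omega\|_1$. Multiply each $\omega_j$ by $1+a_j/(2\eta_0M)$. This increases $\|\omega\|_1$ by a factor of at most $1+1/M$. Let $\bar a_j$ be the average of $a_j$ over the rounds. Since $2^x\le1+x$ on $[0,1]$, we get $2^{T\bar a_j/(2\eta_0M)}\le Me^{T/M}$, and hence $\bar a_j\le5\eta_0$. We output the result of a uniformly random round.
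\end{proof}

\subsection{Proof of Lemma~\ref{lem:weighted}}
If no component of $G$ has more than $|K|/2$ terminals, the identity map suffices. Otherwise we work inside that component, so we assume that $G$ is connected. Distances refer to $\ell$.

\paragraph{Centers.} Let $\mu(v)=p(v)+\sum_{e\ni v}c(e)\ell(e)$, so that $\mu(V)\le2$. Let $Z$ be the union of $K$ and the set from Fact~\ref{fact:net}. We call its $O(N\log N)$ elements \emph{centers}. Define
\[
\rho(v)=\dist(v,Z),\qquad B(v)=\{x:\dist(v,x)<\rho(v)\}.
\]
The ball $B(v)$ contains no center, so $\mu(B(v))<1/N$.

Fix a shortest-path forest rooted at $Z$. Let $z(v)$ be the root of the tree containing $v$, and let $P(v)$ be the set of vertices on the forest path from $v$ to $z(v)$, excluding $z(v)$. For $v'\in P(v)$ we have $\rho(v)=\dist(v,v')+\rho(v')$, and therefore
\begin{equation}\label{eq:nest}
B(v')\subseteq B(v)\qquad\text{for all }v'\in P(v).
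\end{equation}

\paragraph{The Auxiliary Graph.} We define a graph $\Gamma$ with node weights $w$. Each node is associated with a subset of $V$, and there are two kinds of nodes.
\begin{itemize}
\itemsep0.1em
\item For each center $z$ there is the \emph{cell} $\{v:z(v)=z\}$, of weight $1/N$.
\item For each $x\notin Z$ there is the node
\[
R_x=\{v\notin Z:\ \dist(x,v')\le\rho(v')/4\text{ for some }v'\in P(v)\},
\]
of weight $\mu(x)$.
\end{itemize}
Two nodes are adjacent if their sets intersect or are joined by an edge of $G$. The graph $\Gamma$ is connected, and its total weight is $w(\Gamma)=O(\log N)$. A terminal lies in exactly one node, namely its cell, and we identify it with this node. Intuitively, the nodes containing $v$ are the resources spent in contracting $v$ onto $z(v)$: one center, and the mass close to $P(v)$.

For a nonempty set $T\subseteq K$, consider a random path $\pi$ in $\Gamma$ whose two ends are independent and uniform in $T$. The path may consist of a single node. Let $F(T)$ be the largest $F$ for which some such random path satisfies $F\cdot\Pr[R\in\pi]\le w(R)$ for every node $R$.

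\begin{lemma}\label{lem:cross}
For every nonempty $T\subseteq K$ we have $F(T)\le F^*$, where $F^*=O(\sqrt{\log N/N})$.
\end{lemma}
\begin{proof}
We first turn a path $\pi$ of $\Gamma$ between two terminals into a walk $W(\pi)$ of $G$ between the same terminals. In each node of $\pi$ choose an entry vertex and an exit vertex, called its \emph{ports}. The first entry and the last exit are the two terminals, and every other exit is equal or adjacent to the next entry. In a cell, join both ports to the center along the forest. In a node $R_x$, join each port $v$ to $x$ as follows: follow the forest to a vertex $v'\in P(v)$ with $\dist(x,v')\le\rho(v')/4$, and then take a shortest path from $v'$ to $x$. We call this shortest path a \emph{link}. Every vertex $u$ on it has $\rho(u)\ge3\rho(v')/4$. Hence the part of the walk belonging to $R_x$ contains no center, and
\begin{equation}\label{eq:link}
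\dist(u,x)\le\min\{\rho(u),\rho(x)\}/3\qquad\text{for every $u$ on a link of }R_x.
\end{equation}

Let $\mathcal N(\pi)$ consist of the following nodes:
\begin{itemize}
\itemsep0.1em
\item for every port $v$, the cell of $v$ and all $R_{x'}$ with $x'\in B(v)$;
\item for every $R_x\in\pi$, all $R_{x'}$ with $x'\in B(x)$.
\end{itemize}
If $\pi$ has $|\pi|$ nodes, then $w(\mathcal N(\pi))\le5|\pi|/N$.

We claim that if $W(\pi)$ and $W(\pi')$ share a vertex $u$, then $\pi'$ meets $\mathcal N(\pi)$ or $\pi$ meets $\mathcal N(\pi')$. Suppose first that one of the walks, say $W(\pi)$, contains $u$ on the forest path from a port $v$. Let $R'$ be a node of $\pi'$ whose part of $W(\pi')$ contains $u$. If $R'$ is a cell, then it is the cell of $u$, which is the cell of $v$. If $R'=R_{x'}$, then $u\notin Z$, so $u\in P(v)$. Moreover $x'\in B(u)$. This follows from~\eqref{eq:link} if $u$ lies on a link of $R_{x'}$. Otherwise $x'\in B(u')$ for some $u'\in P(u)$, and it follows from~\eqref{eq:nest}. Thus $x'\in B(v)$ by~\eqref{eq:nest}, and in both cases $R'\in\mathcal N(\pi)$. The remaining case is that $u$ lies on a link of some $R_x\in\pi$ and on a link of some $R_{x'}\in\pi'$. Then~\eqref{eq:link} gives $\rho(u)\le4\rho(x)/3$ and
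\[
\dist(x,x')\le\rho(x)/3+\rho(u)/3\le7\rho(x)/9.
\]
So $x'\in B(x)$, which proves the claim.

Now let $\pi,\pi'$ be independent copies of a random path attaining $F=F(T)$. We have $\E|\pi|\le w(\Gamma)/F$, and the claim gives
\begin{equation}\label{eq:meet}
\Pr[W(\pi)\text{ meets }W(\pi')]\le\frac{2\,\E[w(\mathcal N(\pi))]}{F}\le\frac{10\,w(\Gamma)}{NF^2}.
\end{equation}

It remains to show that the left side is at least $1/(2h^4)$. Choose independent uniform terminals $a_i$ and $b_{ij}$ from $T$, for $1\le i,j\le h$ with $i\ne j$. For each pair $(a_i,b_{ij})$, and for each pair $(b_{ij},b_{ji})$ with $i<j$, independently draw $\pi$ conditioned on having these ends. Two pairs that share no random variable receive independent copies of $\pi$, and there are at most $2h^4$ ways to choose two such pairs. If the probability in~\eqref{eq:meet} were below $1/(2h^4)$, then in some outcome any two such pairs would receive disjoint walks. The sets $A_i=\bigcup_jW(a_i,b_{ij})$ would be connected and pairwise disjoint. The walks $W(b_{ij},b_{ji})$ would be pairwise disjoint, and each would join $A_i$ to $A_j$ while avoiding all other sets $A_l$. This gives a $K_h$-minor, a contradiction.
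\end{proof}

The next step is the usual rounding for node-capacitated flows~\cite{LR99,FHL08}. We include the proof.

\begin{lemma}\label{lem:lr}
In expected polynomial time one can find a node set $\Sigma$ with $w(\Sigma)=O(F^*\log N)$ such that each component of $\Gamma-\Sigma$ contains at most $|K|/2$ terminals.
\end{lemma}
\begin{proof}
For nonempty $T\subseteq K$, we will find a node set and an integer $j\ge1$ such that the set has weight $O(F^*\log N)\cdot j/|T|$, and its removal leaves at most $|T|-j$ nodes of $T$ in any component. We apply this as long as some component has more than $|K|/2$ terminals, taking these terminals as $T$. The values of $j$ sum to at most $|K|$, so the total weight is as claimed.

By duality there are node lengths $x\ge0$ with $\sum_Rw(R)x_R=F(T)$ such that the shortest path between independent uniform $a,b\in T$ has expected length $1$. Give each edge $RR'$ the length $(x_R+x_{R'})/2$, and let $d_\Gamma$ be the resulting distance. Then $\E[d_\Gamma(a,b)]+\E[x_a]=1$. If $\E[x_a]\ge1/2$, some node of $T$ has weight at most $2F(T)/|T|$, and we take this node with $j=1$.

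Otherwise, Bourgain's embedding~\cite{Bou85} yields a set $A\subseteq T$ such that $g=d_\Gamma(\cdot,A)$ satisfies $\E|g(a)-g(b)|=\Omega(1/\log N)$. For real $t$ let $\Sigma_t=\{R:|g(R)-t|\le x_R/2\}$. Every edge between $\{g\le t\}$ and $\{g>t\}$ has an end in $\Sigma_t$. Let $j_t$ be the smaller of the numbers of nodes of $T$ on these two sides. Then
\[
\int w(\Sigma_t)\,dt=F(T),\qquad\int\frac{j_t}{|T|}\,dt\ge\tfrac12\,\E|g(a)-g(b)|.
\]
So some threshold $t$ gives the required set.
\end{proof}

\paragraph{The Separator.} Let $S$ be the set of vertices $v$ such that \emph{every} node containing $v$ belongs to $\Sigma$. A path in $G-S$ between two terminals gives a walk between them in $\Gamma-\Sigma$. Hence each component of $G-S$ has at most $|K|/2$ terminals. Let
\[
C=\{z(v):v\in S\},\qquad Y=\bigcup_{v\in S}P(v).
\]
The cells of the centers in $C$ belong to $\Sigma$, so $|C|\le Nw(\Sigma)=O(\sqrt N\log^2N)$. Also $S\subseteq Y\cup C$. If $Y$ is empty, we return the identity map and $C$.

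\paragraph{The Contraction.} For $u\in V$, let $y_u\in Y$ minimize $\dist(u,y)/\rho(y)$, and let $\theta(u)$ be this minimum. Set $U^*=\{u:\theta(u)\le1/4\}$. A vertex $u\in U^*$ is not a center, and $R_u$ contains a vertex of $S$, so $R_u\in\Sigma$. Therefore
\begin{equation}\label{eq:mass}
\mu(U^*)\le w(\Sigma).
\end{equation}

Choose $\theta\in[0,1/4]$ uniformly and let $U=\{u:\theta(u)\le\theta\}$, so that $Y\subseteq U\subseteq U^*$. Let $G_U$ be the graph $G[U\cup C]$ without the edges that have both ends in $C$. For $u\in U$, a shortest path from $u$ to $y_u$ stays in $U$, and the forest path from $y_u$ stays in $Y$ until it reaches $C$. Thus $u$ is within distance $\frac54\rho(y_u)$ of some $z\in C$ in $G_U$.

Apply Fact~\ref{fact:zero} to each component of $G_U$ to obtain $\varphi:U\cup C\to C$, and extend $\varphi$ by the identity. This is a retraction whose set of moved vertices is $U$. Since $G_\varphi-C=G-(U\cup C)$ is a subgraph of $G-S$, the set $C$ is balanced. The detours are as follows.
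\begin{itemize}
\item If $uv$ is an edge of $G_U$, take a shortest path from $\varphi(u)$ to $\varphi(v)$ in $G_U$. Given $\theta$, its expected length is at most $\alpha\ell(uv)$.
\item If $u\in U$ and $v\notin U\cup C$, take a shortest path from $u$ to $\varphi(u)$ in $G_U$. Going through the vertex $z=\varphi(z)$ above shows that, given $\theta$, its expected length is at most $(1+\alpha)\frac54\rho(y_u)$. This case requires $\theta(u)\le\theta<\theta(v)\le\theta(u)+\ell(uv)/\rho(y_u)$, so it has probability at most $4\ell(uv)/\rho(y_u)$.
\item All other edges have no moved endpoint, and their detours are empty.
\end{itemize}
Only edges with an end in $U^*$ contribute. Hence
\[
\E\Bigl[\sum_e\load(e)\ell(e)+p(U)\Bigr]\le6(1+\alpha)\,\mu(U^*),
\]
which is $O(\log^2N/\sqrt N)$ by~\eqref{eq:mass} and Lemmas~\ref{lem:cross} and~\ref{lem:lr}. We repeat the random choices until the value is at most twice this bound. This proves Lemma~\ref{lem:weighted}, and with it Theorem~\ref{thm:sep}.

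\section{Vertex Sparsifiers for a Constant Number of Terminals}\label{sec:base}
This section supplies the base case of our recursion. It does not use minor-freeness.

\begin{lemma}\label{lem:base}
For all $\tau$ and $\eps\in(0,1)$ there is a number $f(\tau,\eps)$ such that every network $G$ with at most $\tau$ terminals has a $K$-minor $H$ with at most $f(\tau,\eps)$ edges and $\val_G\le\val_H\le(1+\eps)\val_G$.
\end{lemma}

The difficulty is that the flow values of different terminal pairs can be arbitrarily far apart, so the functions $\val_G$ do not form a compact family in the multiplicative sense. We separate the scales by cutting length functions into annuli. Given lengths $\ell$, view each edge as a line segment. For $0\le\rho<\rho'\le\infty$, let $\ell[\rho,\rho'](e)$ be the length of the part of $e$ whose distance from $K$ lies in $(\rho,\rho']$.

\begin{lemma}\label{lem:annulus}
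If $|K|\le\tau$, then $\dist_{\ell[\rho,\rho']}(a,b)\ge\min\{\dist_\ell(a,b),\rho'\}-2\tau\rho$ for all $a,b\in K$.
\end{lemma}
\begin{proof}
Follow any path from $a$ to $b$, and stop early if it reaches distance $\rho'$ from $K$. Along the way, the $1$-Lipschitz function $\dist_\ell(a,\cdot)$ takes every value between $0$ and $\min\{\dist_\ell(a,b),\rho'\}$. The points within distance $\rho$ of $K$ account for at most $\tau$ intervals of values, each of length $2\rho$. All other values are taken inside the annulus.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Components can be treated separately and parallel edges can be merged. So it suffices to consider simple connected networks with a fixed terminal set $K$ of size $\tau\ge2$. Suppose that for every $n$ some such network $G_n$ has no suitable $K$-minor with at most $n$ edges. In this proof $m$ and $n$ are just indices, and we pass to subsequences freely. By Fact~\ref{fact:rs}, we may assume that $G_m$ is a $K$-minor of $G_n$ whenever $m<n$.

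\medskip\noindent\emph{Scales.} Let $\lambda_n(p)>0$ be the max flow value of the terminal pair $p$ in $G_n$. We may assume that all ratios $\lambda_n(p)/\lambda_n(p')$ converge in $[0,\infty]$. The pairs then fall into classes $\Pi_1,\dots,\Pi_J$, with numbers $a_{n,j}>0$ and a constant $A$ such that
\[
1/A\le\lambda_n(p)/a_{n,j}\le A\ \text{ for }p\in\Pi_j,\qquad a_{n,j+1}/a_{n,j}\to0\ \text{ as }n\to\infty.
\]
For a vector $y\ge0$ on the pairs, let $y^j$ agree with $y$ on $\Pi_j$ and vanish elsewhere. Define
\[
\sigma_n(y)=\sum_jy^j/a_{n,j},\qquad\psi_n(y)=\val_{G_n}(\sigma_n(y)).
\]
Monotonicity and subadditivity give $\psi_n(y)\ge\|y\|_\infty/A$ and $|\psi_n(y)-\psi_n(y')|\le A\|y-y'\|_1$. By the Arzel\`a--Ascoli theorem, we may assume that $\psi_n\to\psi$ uniformly on bounded sets.

\medskip\noindent\emph{The scales decouple in the limit.} We claim that
\begin{equation}\label{eq:decouple}
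\psi(y)=\sum_j\psi(y^j).
\end{equation}
Subadditivity gives ``$\le$''. For the converse, let $\ell$ be optimal in~\eqref{eq:dual} for $\psi_n(y)$. Put $\rho_0=0$, $\rho_J=\infty$, and $\rho_j=(a_{n,j}a_{n,j+1})^{-1/2}$ for $0<j<J$. Then $a_{n,j}\rho_{j-1}\to0$ and $a_{n,j}\rho_j\to\infty$. By Lemma~\ref{lem:annulus}, each pair $p\in\Pi_j$ has distance at least $(y(p)-o(1))/a_{n,j}$ under $\ell[\rho_{j-1},\rho_j]$. So this length function has volume at least $\psi_n(y^j)-o(1)$. These $J$ volumes sum to the volume of $\ell$, which proves~\eqref{eq:decouple}.

\medskip\noindent\emph{One graph for all large $n$.} Fix a small $\xi\in(0,1)$. Below, the constants in $O(\cdot)$ depend only on $\tau$ and $A$. Let $\mathcal Y_j$ be the finite set of vectors supported on $\Pi_j$ whose entries are multiples of $\xi$ in $[0,2\tau+2]$. Consider an index $m$. For $\bar y\in\mathcal Y_j$, let $\ell_{j,\bar y}$ be optimal lengths on $G_m$ for $\psi_m(\bar y)$, which have volume $O(1)$. Put $\ell'_{j,\bar y}=\ell_{j,\bar y}[\xi/a_{m,j},\infty]$ and
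\[
E_i=\{e\in E(G_m):\ \ell'_{j,\bar y}(e)=0\text{ for all }j>i\text{ and }\bar y\in\mathcal Y_j\}.
\]
A path that starts at a terminal and uses an edge outside $E_i$ is longer than $\xi/a_{m,j}$ under some $\ell_{j,\bar y}$ with $j>i$. So in any feasible flow in $G_m$, such paths carry at most $\sum_{j>i}|\mathcal Y_j|\cdot O(a_{m,j}/\xi)$ units. We fix $m$ so large that this is at most $\xi a_{m,i}$ for every $i$, and that $|\psi_m-\psi|\le\xi$ on vectors with entries in $[0,2\tau+2]$.

For $n>m$, let $H_n$ be the graph $G_m$ with its capacities $c$ replaced by
\[
c_n(e)=c(e)\sum_{i\,:\,e\in E_i}\frac{a_{n,i}}{a_{m,i}}.
\]
These are positive because $E_J=E(G_m)$, and $H_n$ is a $K$-minor of $G_n$. Let $y$ have entries in $[0,1]$. We estimate $\val_{H_n}(\sigma_n(y))$ from both sides.

For the lower bound, take for each $i$ an optimal flow for $\psi_m(y^i)$ and discard its paths that leave $E_i$. This loses profit at most $\xi$. Multiply the rest by $a_{n,i}/a_{m,i}$. The sum of these $J$ flows is feasible in $H_n$. By~\eqref{eq:decouple}, its profit under $\sigma_n(y)$ is at least $\sum_i(\psi(y^i)-2\xi)=\psi(y)-O(\xi)$.

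For the upper bound, fix $j$. Choose $\bar y\in\mathcal Y_j$ that exceeds $y^j$ by between $2\tau\xi$ and $(2\tau+1)\xi$ in each coordinate of $\Pi_j$. By Lemma~\ref{lem:annulus}, the lengths $(a_{m,j}/a_{n,j})\,\ell'_{j,\bar y}$ are feasible for $\sigma_n(y^j)$. Their volume in $H_n$ is
\[
\sum_i\frac{a_{n,i}\,a_{m,j}}{a_{n,j}\,a_{m,i}}\sum_{e\in E_i}c(e)\,\ell'_{j,\bar y}(e).
\]
The terms with $i<j$ vanish by the definition of $E_i$. The term $i=j$ is at most $\psi_m(\bar y)\le\psi(y^j)+O(\xi)$. The terms with $i>j$ tend to $0$ as $n\to\infty$, uniformly in $y$. Summing over $j$ and using~\eqref{eq:decouple} gives $\val_{H_n}(\sigma_n(y))\le\psi(y)+O(\xi)$ for large $n$.

Thus, for large $n$, we have $|\val_{H_n}(\sigma_n(y))-\psi_n(y)|=O(\xi)$ whenever $\|y\|_\infty=1$. For such $y$ we have $\psi_n(y)\ge1/A$, so by homogeneity $\val_{H_n}(\sigma)=(1\pm O(\xi))\val_{G_n}(\sigma)$ for all $\sigma$. Choose $\xi$ small enough and scale the capacities of $H_n$ by $1+O(\xi)$. For $n\ge|E(G_m)|$ this contradicts the choice of $G_n$.
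\end{proof}

\begin{lemma}\label{lem:find}
Fix $\tau$ and $\eps$. Given a network $G$ with $m$ edges, at most $\tau$ terminals and capacities in $[n^{-O(1)},n^{O(1)}]$, one can compute in time $\tilde O(\mathrm{poly}(m))$ a $K$-minor $H$ with $O(1)$ edges and $\val_G\le\val_H\le(1+\eps)\val_G$. The capacities of $H$ again lie in $[n^{-O(1)},n^{O(1)}]$.
\end{lemma}
\begin{proof}
We treat each component separately, so let $G$ be connected, with smallest capacity $c_{\min}$ and total capacity $c(E)$. For $t=1,2,\dots$, list all $K$-minors with at most $t$ edges and no isolated non-terminal, using Fact~\ref{fact:rs}. For each of them, try all capacities that are powers of $1+\eps/8$ between $\eps c_{\min}/(8t)$ and $2c(E)$. Return the first candidate with $\mathcal D(G)\subseteq\mathcal D(H)\subseteq(1+\eps)\mathcal D(G)$. This test takes one linear program on $G$ for each facet and each vertex of $\mathcal D(H)$. For bounded $t$ there are $\log^{O(1)}n$ candidates, each with $O(1)$ facets and vertices.

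The search stops by $t=f(\tau,\eps/8)$. Indeed, take the minor from Lemma~\ref{lem:base} with error $\eps/8$. Capping its capacities at $c(E)$ preserves $\mathcal D(G)\subseteq\mathcal D(H)$, because a feasible flow in $G$ has total value at most $c(E)$. Raising small capacities to $\eps c_{\min}/(8t)$ increases $\val_H(\sigma)$ by at most $\frac\eps8c_{\min}\|\sigma\|_\infty\le\frac\eps8\val_G(\sigma)$. Rounding up costs a further factor $1+\eps/8$, and $(1+\eps/4)(1+\eps/8)\le1+\eps$.
\end{proof}

\section{Dynamic Flows in Minor-Free Graphs}\label{sec:dyn}
We first maintain a sparsifier of one region, where we can afford polynomial time but only few changes to the output. We then combine the regions, and finally apply the construction repeatedly.

\subsection{A Sparsifier with Few Changes}
\begin{lemma}\label{lem:region}
Fix $h$, $\eps\in(0,1)$ and $\gamma\in(0,1/4]$. Let $G$ be a $K_h$-minor-free network that initially has $m$ edges and no isolated vertices. Suppose that each operation either adds a vertex to $K$ or deletes an edge with both ends in $K$. One can maintain a $K$-minor $H$ with $O(|K|)$ edges that is, at every time, a $(1+\eps)$-sparsifier of $(G,K)$. The first $j$ operations cause $O(jm^{2\gamma})$ edge insertions and deletions in $H$ in expectation. The initialization and each operation take expected time $\tilde O(\mathrm{poly}(m))$.
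\end{lemma}

We may assume that we are given a \emph{budget} $k$ with $|K|\le k$ at all times, and aim for size $O(k)$. Indeed, we start with $k=2|K|$, and restart with $k=2|K|$ whenever the budget is exceeded. Restarts cause $O(1)$ amortized changes per operation, and $k=O(m)$.

\paragraph{Data Structure.} The data structure is a binary tree. Each node has a network, a terminal set, a budget and an output. Let $k_0$ be a sufficiently large constant. A node with budget $k\le k_0$ is a leaf. Its output is given by Lemma~\ref{lem:find} with error $\eps/3$, using new names for the non-terminals, and is recomputed after every operation.

For a node with network $G$, terminals $K$ and budget $k>k_0$, put
\[
N=\lceil k^{2-2\gamma}\rceil,\qquad b=\lceil k^{1-2\gamma}\rceil.
\]
To \emph{rebuild} the node, we sample a retraction $\varphi$ and a balanced set $C$ from Lemma~\ref{lem:sep}, for the current $G$ and $K$. Since $k_0$ is large, we have $|C|,b\le k^{1-\gamma/2}$ and $\eta\le1/(2b)$. We group the components of $G_\varphi-C$ into two vertex sets $V_1,V_2$ with at most $2|K|/3$ terminals each. Child $i$ receives the network $G_\varphi[V_i\cup C]$, except that edges inside $C$ go only to the first child. Its terminals are $(K\cap V_i)\cup C$, and its budget is $k_i=|K\cap V_i|+|C|+b$. Thus
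\begin{equation}\label{eq:budget}
k_1,k_2\le3k/4,\qquad k_1+k_2\le(1+4k^{-\gamma/2})\,k.
\end{equation}
The children are built from scratch with independent randomness. The output of the node is the union of their outputs.

\paragraph{Handling Terminal Additions and Edge Deletions.} An internal node divides its terminal additions into \emph{epochs} of $b$ additions, and is rebuilt at the end of each epoch. It is also rebuilt whenever the new terminal $v$ is moved by the current $\varphi$; we call this a \emph{forced} rebuild. In all other cases we pass $v$ to child $i$ if $v\in V_i$, and do nothing further if $v\in C$. A child receives at most $b$ additions during its lifetime, so its budget is respected. No terminal is ever moved by the current retraction. Hence an edge between two terminals belongs to one child and joins two terminals there, and we pass its deletion to that child.

\begin{proof}[Proof of Lemma~\ref{lem:region}]
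Once the random choices of its ancestors are fixed, a node receives a fixed sequence of operations. Consider $j'\le b$ additions that form an epoch or a prefix of one. A newly sampled retraction moves one of the vertices still to come among them with probability at most $j'\eta\le1/2$. The expected number of forced rebuilds during these additions is therefore at most
\begin{equation}\label{eq:forced}
\sum_{i\ge1}(j'\eta)^i\le2j'\eta\le j'/b.
\end{equation}

Define $\Phi(k)=1$ for $k\le k_0$. For larger $k$, let $\Phi(k)$ be the maximum of $(1+4l^{-\gamma/2})\,\Phi(\lfloor3l/4\rfloor)$ over integers $k_0<l\le k$. The function $\Phi$ is nondecreasing, and for large $k_0$,
\[
\Phi(k)\le\prod_{i\ge0}\Bigl(1+4\bigl((4/3)^ik_0\bigr)^{-\gamma/2}\Bigr)\le1+\eps/3.
\]

\medskip\noindent\emph{Size and time.} By~\eqref{eq:budget} and induction, the budgets of the leaves below a node sum to at most $\Phi(k)k\le2k$. So the node has $O(k)$ descendants, and its output has $O(k)$ edges. An operation follows one path down the tree and recomputes at most one subtree, which gives the time bound.

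\medskip\noindent\emph{Quality.} We show by induction that the output of a node is a $K$-minor and a $(1+\eps/3)\Phi(k)$-sparsifier of its current network $G$. This is clear for leaves. For an internal node, fix a time and a profit vector $\sigma$, and let $d$ be an optimal pseudometric for $\val_G(\sigma)$. Note that $d$ does not depend on the random choices of the node.

The load of an edge $e$ under the current retraction is at most the sum of its loads under all retractions sampled for the current epoch. By~\eqref{eq:forced}, the expected number of these retractions is at most $2$. Conditioned on everything before it is drawn, each has expected load at most $\eta c(e)$. Hence $\E[\load(e)]\le2\eta c(e)$, and Lemma~\ref{lem:load} gives
\[
\val_{G_\varphi}(\sigma)\ge\val_G(\sigma),\qquad\E[\val_{G_\varphi}(\sigma)]\le(1+2\eta)\val_G(\sigma)\le(1+k^{-\gamma/2})\val_G(\sigma).
\]
Now condition on the choices of the node. By induction and Lemma~\ref{lem:glue}, its output is a $K$-minor and a $(1+\eps/3)\Phi(\lfloor3k/4\rfloor)$-sparsifier of $(G_\varphi,K)$. This completes the induction, and $(1+\eps/3)^2\le1+\eps$.

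\medskip\noindent\emph{Changes.} By~\eqref{eq:forced}, the first $j$ operations at a node cause at most $2j/b$ rebuilds in expectation, and each changes $O(k)$ edges. Every other operation is passed to at most one child. So the expected number $\Delta(k)$ of changes per operation satisfies $\Delta(k)\le O(k/b)+\Delta(\lfloor3k/4\rfloor)$, with $\Delta(k)=O(1)$ at the leaves. This gives $\Delta(k)=O(k^{2\gamma})$.
\end{proof}

\subsection{Shrinking a Fully Dynamic Graph}
\begin{lemma}\label{lem:level}
Fix $h,\eps,\gamma$ as in Lemma~\ref{lem:region}, and let $r$ be as in Fact~\ref{fact:div}. Let $G$ be a $K_h$-minor-free network subject to insertions and deletions of edges and terminals, and let $m$ be its current number of edges. One can maintain a $K$-minor $H$ with $O(1+m/r^{1/3}+|K|)$ edges that is, at every time, a $(1+\eps)$-sparsifier of $(G,K)$. In expectation, each operation causes $O(r^{2\gamma})$ amortized changes to $H$ and takes $\tilde O(r^{c_0})$ amortized time, where $c_0\ge1$ depends only on $h$.
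\end{lemma}
\begin{proof}
We merge parallel edges, so that $G$ is simple. An edge update then becomes at most one deletion and one insertion. Let $X=1+m/r^{1/3}+|K|$. We work in phases. A phase that begins with $X=X_0$ lasts $\lceil X_0/2\rceil$ operations. Each operation changes $X$ by at most $1$, so $X=\Theta(X_0)$ throughout the phase.

At the start of a phase we compute a division by Fact~\ref{fact:div}, and initialize Lemma~\ref{lem:region} on each region. The terminals of a region are its boundary vertices and its vertices in $K$. The network $H$ consists of $K$, the outputs of the regions, and the edges inserted during the phase that are still present. To \emph{expose} a vertex means to make it a terminal of every region containing it. This affects at most one region, since boundary vertices are terminals already.
\begin{itemize}
\itemsep0.1em
\item To insert an edge, expose its ends and add the edge to $H$.
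\item To delete an edge inserted in this phase, remove it from $H$. To delete any other edge, expose its ends and delete it in its region.
\item To add a terminal, expose it. A removed terminal stays exposed until the phase ends.
\end{itemize}
By Lemma~\ref{lem:glue}, with the inserted edges as one additional part, $H$ is a $K$-minor and a $(1+\eps)$-sparsifier. The regions have $O(X_0)$ terminals in total, so $H$ has $O(X)$ edges. Each operation causes $O(1)$ operations on regions of size $O(r)$. Starting a phase changes $O(X_0)$ edges and takes expected time $\tilde O(X_0\,\mathrm{poly}(r))$, which we charge to the operations of the preceding phase.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:flow} and~\ref{thm:spars}}
\paragraph{Data Structure.} Put
\[
\beta=\frac{\delta}{3c_0},\qquad r=n^\beta,\qquad L=\Bigl\lceil\frac3\beta\Bigr\rceil,\qquad\gamma=\frac{\delta}{24}.
\]
Let $G_0=G$. For $0\le i<L$, let $G_{i+1}$ be the network maintained by Lemma~\ref{lem:level} for $(G_i,K)$, with error $\eps/(2L)$ and independent randomness. Each $G_i$ is a $K$-minor of $G$, and hence $K_h$-minor-free. Since $L$ is constant, all capacities stay in $[n^{-O(1)},n^{O(1)}]$. The graph $G_0$ has $O(n)$ edges and $r^{L/3}\ge n$, so $G_L$ has $O(|K|+1)$ edges.

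\paragraph{Handling Edge Insertions/Deletions and Terminal Changes.} After level $i$ has processed an operation, we pass the net changes of $G_{i+1}$ to the next level. We pass first the deletions, then the insertions, and last the change to $K$, if there is one. Every intermediate graph is a subgraph of the old or the new $G_{i+1}$, so it is $K_h$-minor-free.

Once the random choices of the earlier levels are fixed, each level receives a fixed sequence of operations. Lemma~\ref{lem:level} therefore applies level by level. It follows that $G_L$ is a sparsifier of $(G,K)$ of quality $(1+\eps/(2L))^L\le1+\eps$. It also follows that the expected amortized number of operations reaching any level is $O(r^{2\gamma L})$. As $\beta L\le4$, this is $O(n^{\delta/3})$. Each of these operations costs $\tilde O(r^{c_0})=\tilde O(n^{\delta/3})$ time. The expected amortized time is thus $\tilde O(n^{2\delta/3})$, which proves Theorem~\ref{thm:spars}.

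\paragraph{Handling Queries.} We run $\Theta(\log n)$ independent copies of this data structure with error $\eps/2$, and keep $K$ empty between queries. A \textsc{MaxFlow} query is a \textsc{ConcurrentFlow} query with one unit demand. Given demands $D$ on $k$ pairs, we add their endpoints to $K$. For the sparsifier $H$ of each copy, which has $O(k)$ edges, we compute $\lambda_H(D)$ by linear programming. We return the smallest value found and remove the terminals again.

By~\eqref{eq:conc}, we always have $\lambda_H(D)\ge\lambda_G(D)$. Using the vector $\sigma$ that attains the minimum in~\eqref{eq:conc} for $G$, we also get $\E[\lambda_H(D)]\le(1+\eps/2)\lambda_G(D)$. By Markov's inequality applied to $\lambda_H(D)-\lambda_G(D)$, each copy returns at most $(1+\eps)\lambda_G(D)$ with probability at least $1/2$. So the minimum does so with high probability. The expected amortized time of the query is $\tilde O(kn^{2\delta/3})+(k\log n)^{O(1)}$. This proves Theorem~\ref{thm:flow}.

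\end{document}
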